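\documentclass[reqno,11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{url,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\opname}[1]{\operatorname{\mathsf{#1}}}
\newcommand{\Hom}{\opname{Hom}}
\newcommand{\sHom}{\underline{\opname{Hom}}}
\newcommand{\RHom}{\opname{RHom}}
\newcommand{\End}{\opname{End}}
\newcommand{\Ext}{\opname{Ext}}
\newcommand{\Tor}{\opname{Tor}}
\newcommand{\Sym}{\opname{Sym}}
\newcommand{\Spec}{\opname{Spec}}
\newcommand{\coh}{\opname{coh}}
\newcommand{\Perf}{\opname{Perf}}
\newcommand{\gr}{\opname{gr}}
\newcommand{\length}{\opname{length}}
\newcommand{\cExt}{\mathcal{E}\mathit{xt}}
\newcommand{\cRHom}{\mathsf{R}\mathcal{H}\mathit{om}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
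\newcommand{\PP}{\mathbb{P}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\hE}{\widehat{E}}

\numberwithin{equation}{section}

\begin{document}

\title{Singular equivalences preserve the Gorenstein property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the singularity category of a commutative Noetherian ring, or of a quasi-projective scheme over such a ring, determines whether it is Gorenstein and whether it is a local complete intersection. For singular local rings, it also determines the residue field and, in the Gorenstein case, the parity of the Krull dimension. The only exceptions are hypersurfaces of residue characteristic two. In that case we construct a Kn\"orrer periodicity of period one, which gives singular equivalences between Gorenstein rings of odd and even Krull dimension.
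\end{abstract}

\maketitle

\section{Introduction}
\noindent
The singularity category $D_{sg}(X)=D^b(\coh X)/\Perf(X)$ of Buchweitz \cite{Buchweitz} and Orlov \cite{Orlov04} vanishes precisely when the Noetherian scheme $X$ is regular. Regularity is the first step of the hierarchy
\begin{align*}
\text{regular}\ \Rightarrow\ \text{local complete intersection}\ \Rightarrow\ \text{Gorenstein}\ \Rightarrow\ \text{Cohen--Macaulay},
\end{align*}
and it is a basic problem to decide which of the later steps are preserved by \emph{singular equivalences}, i.e.\ by triangle equivalences between singularity categories.

Such equivalences can change a singularity considerably. Kn\"orrer periodicity \cite{Knoerrer} preserves neither reducedness nor normality, and Orlov's equivalences \cite{Orlov06} turn complete intersections of any codimension into hypersurfaces. Kalck \cite{Kalck} showed that the non-Gorenstein quotient singularities $\frac12(1,1,1)$ and $\frac14(1,1)$ are singularly equivalent, so even the parity of the Krull dimension can change. For \emph{noncommutative} rings the Gorenstein property is lost as well: there are non-Gorenstein algebras with radical square zero that are singularly equivalent to the dual numbers, cf.~\cite{Chen}. Positive results in that setting need equivalences of a special form, see e.g.~\cite{HQW}.

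In the commutative case, Matsui \cite{Matsui}, Kalck \cite{KalckMF} and Puthenpurakal \cite{Put1, Put2} have found a number of singular invariants. The results closest to ours are those of \cite{Put1,Put2}, which treat two local rings that are \emph{both assumed} to be Gorenstein. Our main result shows that this assumption on one side implies it on the other, in much greater generality. A scheme is called \emph{Gorenstein}, respectively a \emph{local complete intersection}, if all its local rings are Gorenstein, respectively complete intersections.

\begin{thm}\label{T:Main}
Let $X$ and $Y$ be quasi-projective schemes over commutative Noetherian rings $A$ and $B$, for example $X=\Spec A$ and $Y=\Spec B$. Assume that there is a triangle equivalence
\begin{align}
D_{sg}(X)\cong D_{sg}(Y).
\end{align}
\begin{itemize}
\item[(a)] $X$ is Gorenstein if and only if $Y$ is Gorenstein.
\item[(b)] $X$ is a local complete intersection if and only if $Y$ is.
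\end{itemize}
\end{thm}

There is no hypothesis on the singular loci or on the residue fields. The equivalence need not be linear over any ring, and it need not lift to dg enhancements. For local rings we can say more. A local ring is a \emph{hypersurface} if its completion is a quotient of a regular local ring by a principal ideal.

\begin{thm}\label{T:Local}
Let $R$ and $S$ be singular commutative Noetherian local rings with a triangle equivalence $D_{sg}(R)\cong D_{sg}(S)$. Exclude the case that $R$ is a hypersurface of residue characteristic two.
\begin{itemize}
\item[(a)] The residue fields of $R$ and $S$ are isomorphic.
\item[(b)] If $R$ is Gorenstein, then $\dim R-\dim S$ is even. It is zero unless $R$ is a hypersurface.
\end{itemize}
\end{thm}

\begin{rem}
(1) Both parts of Theorem \ref{T:Local} fail in the excluded case. Let $k$ be a field of characteristic two. As special cases of Theorem \ref{T:Two} in the appendix, there are triangle equivalences
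\begin{align}
D_{sg}\big(k\llbracket t,x,z\rrbracket/(x^2+tz^2)\big)&\cong D_{sg}\big(k\llbracket s,u\rrbracket/(u^2)\big),\label{E:Whitney}\\
D_{sg}\big(k\llbracket x,z\rrbracket/(x^2+az^2)\big)&\cong D_{sg}\big(k(\sqrt a)[u]/(u^2)\big)\quad\text{for every non-square }a\in k.\label{E:Imperfect}
\end{align}
We are not aware of earlier singular equivalences between commutative Gorenstein local rings whose dimensions have different parity.

\noindent
(2) For two Gorenstein local rings, Puthenpurakal proved Theorem \ref{T:Main} (b) in \cite{Put1} and the second sentence of Theorem \ref{T:Local} (b) in \cite[Theorem 1.1]{Put2}. He also obtained the parity statement when the completion has a maximal Cohen--Macaulay module $M\not\cong\Omega(M)$ that is free on the punctured spectrum, and he found constraints on the residue fields \cite[Theorem 1.3]{Put2}. For isolated singularities over $\C$, parity statements go back to \cite{Kalck,KalckMF}.

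\noindent
(3) An object $M$ of $D^b(\coh X)$ is perfect if and only if, for each object $N$, we have $\Hom(M,N[n])=0$ for $n\gg0$, cf.~\cite{Orlov06}. So Theorem \ref{T:Main} applies to every triangle equivalence $D^b(\coh X)\cong D^b(\coh Y)$. For the Gorenstein property of Fourier--Mukai partners that are projective over a field, see \cite{HLS}.

\noindent
(4) We do not know whether singular equivalences preserve the Cohen--Macaulay property.
\end{rem}

\subsection{Strategy of proof}
Let $R$ be a singular local ring with residue field $k$, and let $\hE$ be the graded endomorphism ring of $k$ in $D_{sg}(R)$. Avramov \& Veliche \cite{AV} showed that $R$ is Gorenstein if and only if the components of $\hE$ are finite dimensional over $k$. This settles Theorem \ref{T:Main} (a) for linear equivalences between varieties with proper singular loci. In general, it is not clear that finiteness over $k$ can be recognized in the category. Moreover, morphism spaces in $D_{sg}(X)$ can be infinitely generated over $A$ even if $X$ is Gorenstein.

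Our key result is Proposition \ref{P:Key}: if $R$ is not a hypersurface, then the central elements of degree zero in $\hE$ are scalars up to nilpotents. To prove this, we use the description of $D_{sg}(R)$ as a stabilization \cite{KV} to push central elements into the Yoneda algebra $\Ext^*_R(k,k)$, where we can compare leading terms for the Poincar\'e--Birkhoff--Witt filtration. It follows that finite length over \emph{any} ring acting on the category implies finite dimension over $k$. We apply this to morphisms between residue fields of points of $Y$ and of $X$.

Section \ref{S:Prep} contains the results on $\hE$, and Section \ref{S:Proof} deduces the two theorems.

\section{Preparation: stable cohomology of the residue field}\label{S:Prep}
\noindent
Apart from endomorphism rings, all rings are commutative and Noetherian. All schemes are quasi-projective over such a ring. We write $\Hom$ for morphisms in $D^b(\coh X)$ and $\Hom_{sg}$ for morphisms in $D_{sg}(X)$.

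Every $N\in D^b(\coh X)$ has a resolution $G=(\cdots\to G_{j+1}\to G_j\to\cdots)$ by vector bundles, with $G_j=0$ for $j\ll0$. The brutal truncations of $G$ form triangles
\begin{align}\label{E:Trunc}
G_{<j}\to N\to G_{\geq j}\to G_{<j}[1].
\end{align}
Here $G_{<j}$ is perfect, and for $j\gg0$ we have $G_{\geq j}\cong\mathcal F_j[j]$ for a coherent sheaf $\mathcal F_j$. If $M$ and $N$ are finitely generated modules over a ring $R$, then $\mathcal F_j$ is the syzygy $\Omega^j(N)$, and
\begin{align}\label{E:KV}
\Hom_{sg}(M,N)\cong\varinjlim\nolimits_j\sHom_R(\Omega^j(M),\Omega^j(N))
\end{align}
by Keller \& Vossieck \cite{KV}, see also \cite[Section 3]{Bel}. We also need the following standard variant.

\begin{lem}\label{L:Colim}
For $M,N\in D^b(\coh X)$, we have $\Hom_{sg}(M,N)\cong\varinjlim_j\Hom(M,G_{\geq j})$.
\end{lem}
\begin{proof}
The maps $N\to G_{\geq j}$ are invertible in $D_{sg}(X)$, which gives a map from right to left. Since $X$ has finite cohomological dimension, every perfect complex $P$ satisfies $\Hom(P,G_{\geq j})=0$ for $j\gg0$. Hence a morphism $M\to G_{\geq j}$ that factors through a perfect complex vanishes in the colimit. This shows injectivity. If $M\leftarrow M'\to N$ is a roof whose left arrow has perfect cone, then for the same reason $M'\to G_{\geq j}$ extends to $M$ for $j\gg0$. This shows surjectivity.
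\end{proof}

\begin{cor}\label{C:Colim}
Let $M,N\in D^b(\coh X)$.
\begin{itemize}
\item[(a)] For a closed point $x\in X$, localization gives $\Hom_{sg}(k(x),N)\cong\Hom_{D_{sg}(\co_{X,x})}(k(x),N_x)$.
\item[(b)] If $X$ is Gorenstein, then $\Hom_{sg}(M,N[n])\cong\Hom(M,N[n])$ for $n\gg0$.
\item[(c)] If $X=\Spec R$ is Gorenstein, then $\Hom_{sg}(M,N)$ is a finitely generated $R$-module, and its formation commutes with localization.
\end{itemize}
\end{cor}
\begin{proof}
The complexes $\cRHom(k(x),G_{\geq j})$ are supported at $x$, so (a) follows from Lemma \ref{L:Colim}.

If $X$ is Gorenstein, then $\cRHom(M,\co_X)$ has bounded cohomology; in infinite Krull dimension, this is \cite{Goto}. So there is an $n_0$ with $\Hom(M,\mathcal V[n])=0$ for all vector bundles $\mathcal V$ and all $n\geq n_0$. Thus $\Hom(M,G_{\geq j}[n])\to\Hom(M,G_{\geq j+1}[n])$ is bijective whenever $j+n\geq n_0$. Together with Lemma \ref{L:Colim}, this gives (b) and (c).
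\end{proof}

For the rest of this section, $(R,\fm,k)$ is a singular local ring. Part (a) of the next lemma is the argument of Avramov \& Veliche \cite{AV}.

\begin{lem}\label{L:AV}
Let $N$ be a non-zero object of $D_{sg}(R)$.
\begin{itemize}
\item[(a)] If $\Hom_{sg}(k,N)$ is finite dimensional over $k$, then $R$ is Gorenstein.
\item[(b)] We have $\Hom_{sg}(N,k[n])\neq0$ for some $n\in\Z$.
\end{itemize}
\end{lem}
\begin{proof}
(a) Let $G$ be the minimal free resolution of $N$. We have $\RHom(k,G_{<j})\cong\RHom(k,R)\otimes_RG_{<j}$. Using a minimal injective resolution of $R$, we represent $\RHom(k,R)$ by a complex of $k$-vector spaces with zero differential. Then the tensor product has zero differential too. So \eqref{E:Trunc} and Lemma \ref{L:Colim} give an exact sequence
\begin{align}
\Hom_{sg}(k,N)\to\bigoplus_i\Ext^{i+1}_R(k,R)\otimes_k\Tor^R_i(k,N)\to\Hom(k,N[1]).
\end{align}
Its outer terms are finite dimensional. Since $N$ is not perfect, $\Tor_i^R(k,N)\neq0$ for all $i\gg0$. Hence $\Ext^i_R(k,R)=0$ for $i\gg0$, i.e.\ $R$ is Gorenstein.

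(b) Let $N'$ be the tensor product of $N$ with the Koszul complex on generators of $\fm$. It is not perfect, because $k\otimes^{\mathsf L}N'$ is a sum of shifts of $k\otimes^{\mathsf L}N$. It lies in the thick subcategory generated by $N$. It has homology of finite length, so it also lies in the thick subcategory generated by $k$. If (b) failed, we would get $\Hom_{sg}(N',N')=0$, which is absurd.
\end{proof}

Consider the graded $k$-algebras
\begin{align}
E=\bigoplus_{n\geq0}\Hom(k,k[n])\qquad\text{and}\qquad\hE=\bigoplus_{n\in\Z}\Hom_{sg}(k,k[n]),
\end{align}
with product $vu=v[n]\circ u$ for $u$ of degree $n$. Let $Z\subseteq\hE^0$ be the subalgebra of elements of degree zero that commute with all of $\hE$.

The following structure theorem is due to Milnor \& Moore, Andr\'e and Sj\"odin. It holds in every characteristic, see \cite[Theorem 10.2.1 and Section 7]{Avramov}.

\begin{thm}\label{T:PBW}
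The algebra $E$ is the universal enveloping algebra of a graded Lie algebra $\pi=\bigoplus_{n\geq1}\pi^n\subseteq E$. For the increasing filtration of $E$ by the number of factors from $\pi$, we have
\begin{align}
\gr E\cong\Sym(\pi^{\mathrm{even}})\otimes_k{\textstyle\bigwedge}(\pi^{\mathrm{odd}}).
\end{align}
Moreover, $\dim_k\pi^1$ is the embedding dimension of $R$, and $\dim_k\pi^2$ is the number of relations in a minimal Cohen presentation of $\widehat R$. If $R$ is a hypersurface, then $\pi^n=0$ for $n\geq3$.
\end{thm}

In particular, $\pi^2\neq0$, and every non-zero $x\in\pi^2$ is a non-zero-divisor in $\gr E$ and hence in $E$. If $R$ is not a hypersurface, then $\dim_k\pi^2\geq2$, so the Betti numbers $\dim_kE^n$ of $k$ are unbounded. Isomorphic objects of $D_{sg}(R)$ have the same Betti numbers in large degrees. Therefore,
\begin{align}\label{E:Periodic}
k\cong k[r]\text{ in }D_{sg}(R)\text{ for some }r\neq0\quad\Longrightarrow\quad R\text{ is a hypersurface}.
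\end{align}
Part (b) of the next lemma is due to Martsinkovsky \cite{Mart}.

\begin{lem}\label{L:Push}
\begin{itemize}
\item[(a)] For every $u\in\hE^n$ there is a $j$ such that $E^{\geq j}u$ lies in the image of $E\to\hE$.
\item[(b)] The map $E\to\hE$ is injective.
\item[(c)] If $z\in\hE^0$ satisfies $E^{\geq j}z=0$ for some $j$, then $z$ is nilpotent.
\end{itemize}
\end{lem}
\begin{proof}
Let $G$ be the minimal free resolution of $k$, and let $c_j\colon k\to G_{\geq j}\cong\Omega^j(k)[j]$ be the canonical map. Every $v\in E^i$ with $i\geq j$ factors through $c_j$.

(a) By Lemma \ref{L:Colim}, $c_j[n]\circ u$ comes from the derived category for some $j$. Hence so does $vu$.

(b) If $u\in E^n$ vanishes in $\hE$, then $c_j[n]\circ u=0$ in the derived category for some $j$. Thus $E^{\geq j}u=0$ in $E$. Since $E^{\geq j}$ contains a non-zero-divisor, $u=0$.

(c) By \eqref{E:KV}, after increasing $j$ we can write $z=c_j^{-1}\circ f[j]\circ c_j$ for an endomorphism $f$ of the module $M=\Omega^j(k)$. By minimality of $G$, composition with $c_j$ is a bijection $\Hom_R(M,k)\to E^j$. So $E^jz=0$ and (b) show that $\varphi f=0$ for all $\varphi\colon M\to k$, i.e.\ $f(M)\subseteq\fm M$. Evaluation at generators embeds $\End_R(M)$ in some $M^{\oplus b}$. By the Artin--Rees lemma,
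\begin{align*}
f^i\in\End_R(M)\cap\fm^iM^{\oplus b}\subseteq\fm\End_R(M)\qquad\text{for }i\gg0.
\end{align*}
Since $\fm$ annihilates $\hE$, we get $z^i=0$.
\end{proof}

From now on, we view $E$ as a subalgebra of $\hE$.

\begin{prop}\label{P:Key}
Assume that $R$ is not a hypersurface. Then every $z\in Z$ is the sum of a scalar $c\in k$ and a nilpotent element. In other words, $Z$ is a local ring with residue field $k$, and its maximal ideal consists of nilpotent elements.
\end{prop}
\begin{proof}
Choose linearly independent $x,y\in\pi^2$. By Lemma \ref{L:Push} (a), there is an $N>0$ with $E^{\geq2N}z\subseteq E$. Put $a=x^Nz$ and $b=y^Nz$. These are elements of $E^{2N}$, and since $z$ is central they satisfy
\begin{align}\label{E:Ore}
ay^N=x^Nb.
\end{align}

Write $\sigma(w)\in\gr E$ for the leading term of $0\neq w\in E$. We claim that if $a\neq0$, then $\sigma(a)$ is a scalar multiple of $x^N$. Indeed, $x$ and $y$ are non-zero-divisors in $\gr E$, so \eqref{E:Ore} gives $b\neq0$ and $\sigma(a)y^N=x^N\sigma(b)$. By Theorem \ref{T:PBW}, $\gr E$ is a polynomial ring in the central variables $x$ and $y$ over a subalgebra. Hence $x^N$ divides $\sigma(a)$. Both have cohomological degree $2N$, and $E^0=k$. This proves the claim.

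Consequently, there is a $c\in k$ such that $x^N(z-c)$ is zero or has filtration degree less than $N$. The claim also applies to $z-c$, with the same $N$, and it rules out the second possibility. Thus
\begin{align}
x^N(z-c)=0.
\end{align}
For $v\in E^{\geq2N}$, the element $v(z-c)$ lies in $E$, and $x^Nv(z-c)=x^N(z-c)v=0$. Since $x$ is a non-zero-divisor in $E$, we get $v(z-c)=0$. By Lemma \ref{L:Push} (c), $z-c$ is nilpotent.
\end{proof}

For hypersurfaces, $E$ is a Clifford algebra, cf.~\cite{BEH, AV}, and we compute directly. The next result is only needed for Theorem \ref{T:Local}.

\begin{prop}\label{P:Clifford}
Assume that $R$ is a hypersurface and that $\opname{char}k\neq2$.
\begin{itemize}
\item[(a)] The algebra $\hE$ has a central unit $t$ of degree two.
\item[(b)] The conclusion of Proposition \ref{P:Key} holds.
\item[(c)] If $\hE$ has a non-zero central element of odd degree, then $\dim R$ is even.
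\end{itemize}
Here `central' is meant in the ordinary sense, without signs.
\end{prop}
\begin{proof}
We have $\pi=\pi^1\oplus kt$ with $t$ of degree two, and $p:=\dim_k\pi^1=\dim R+1$. The element $t$ is central in $E$, because $\pi^3=0$. The bracket is a symmetric bilinear form on $\pi^1$ with values in $kt$. Diagonalizing it, we get a basis $e_1,\ldots,e_p$ of $\pi^1$ and scalars $q_i\in k$ with
\begin{align}
e_ie_j=-e_je_i\quad(i\neq j),\qquad e_i^2=q_it.
\end{align}
The ordered monomials $e_It^m$, for $I\subseteq\{1,\ldots,p\}$ and $m\geq0$, form a basis of $E$.

(a) Multiplication by $t$ is a bijection $E^n\to E^{n+2}$ for $n\gg0$. So the cone of $t\colon k\to k[2]$ is perfect, and $t$ is a unit in $\hE$. By Lemma \ref{L:Push}, $\hE=E[t^{-1}]$, and hence $t$ is central.

For (b) and (c), we use
\begin{align}
e_Ie_j=(-1)^{|I\setminus\{j\}|}e_je_I,\qquad e_je_I=\begin{cases}\pm e_{I\cup\{j\}}&\text{if }j\notin I,\\ \pm q_je_{I\setminus\{j\}}t&\text{if }j\in I.\end{cases}
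\end{align}
For fixed $j$, distinct basis monomials give multiples of distinct basis monomials. So if $e_It^m$ occurs in a central element of $\hE$, then $e_je_I=0$ whenever $|I\setminus\{j\}|$ is odd.

If $|I|$ is even, this says that $q_j=0$ for all $j\in I$. The $e_j$ with $q_j=0$ generate a nilpotent ideal, which shows (b). If $|I|$ is odd, it says that $I=\{1,\ldots,p\}$. Then $p$ is odd, which shows (c).
\end{proof}

\section{Proof of the Theorems}\label{S:Proof}

\subsection{Proof of Theorem \ref{T:Main} (a)}
We only use that the given equivalence $\Phi\colon D_{sg}(Y)\to D_{sg}(X)$ is additive and commutes with the shift. Assume that $X$ is Gorenstein. Let $y\in Y$ be a closed point, with local ring $R$ and residue field $k$. It suffices to show that $R$ is Gorenstein. So we may assume that $R$ is not a hypersurface, and in particular singular.

By \eqref{E:Trunc}, after composing $\Phi$ with a shift we have $\Phi(k)\cong\ck$ for a coherent sheaf $\ck$ on $X$. By Corollary \ref{C:Colim} (a), the graded endomorphism ring of $\ck$ in $D_{sg}(X)$ is the algebra $\hE$ of $R$. Since $D_{sg}(X)$ is $A$-linear, we obtain a ring homomorphism $A\to Z$. Let $\fp\subset A$ be the preimage of the maximal ideal of $Z$. By Proposition \ref{P:Key}, the elements of $\fp$ become nilpotent in $Z$, and all other elements of $A$ become units. In particular, the homomorphism extends to
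\begin{align}\label{E:rho}
A_\fp\to Z.
\end{align}

Let $W\subseteq X$ be the set of points at which $\ck$ has infinite projective dimension. It is closed, and it is not empty because $\ck\neq0$ in $D_{sg}(X)$. For $x\in W$ and $n\gg0$, Corollary \ref{C:Colim} (b) gives
\begin{align}
\Hom_{D_{sg}(\co_{X,x})}(\ck_x,k(x)[n])\cong\Ext^n_{\co_{X,x}}(\ck_x,k(x))\neq0.
\end{align}
On this $k(x)$-vector space, the elements of $\fp$ act nilpotently and those of $A\setminus\fp$ act invertibly. Hence $x$ lies over $\fp$. So $W$, with its reduced structure, is a quasi-projective scheme over the residue field $\kappa$ of $A_\fp$.

Choose a closed point $x\in W$ and $n\gg0$, and put $N=\Phi^{-1}(k(x)[n])$. By Corollary \ref{C:Colim} (a) and (b),
\begin{align}
H:=\Hom_{D_{sg}(R)}(k,N_y)\cong\Hom_{sg}(\ck,k(x)[n])\cong\Ext^n_{\co_{X,x}}(\ck_x,k(x)).
\end{align}
The ring $Z$ acts on $H$ by precomposition, and this action extends that of $A$. Since $k(x)$ is finite over $\kappa$, the module $H$ is non-zero and has finite length over $A_\fp$. By \eqref{E:rho}, it has finite length over $Z$. By Proposition \ref{P:Key}, its composition factors over $Z$ are isomorphic to $k$. We conclude that
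\begin{align}\label{E:Finite}
0<\dim_kH<\infty\qquad\text{and}\qquad[k:\kappa]<\infty.
\end{align}
Now Lemma \ref{L:AV} (a), applied to $N_y$, shows that $R$ is Gorenstein. The converse follows by symmetry.\qed

\subsection{Proof of Theorem \ref{T:Main} (b)}
Assume that $X$ is a local complete intersection, and keep the notation above. Localizations of complete intersections are complete intersections \cite[Section 7.4]{Avramov}, so it is again enough to consider $R$. By a theorem of Gulliksen \cite{Gul80}, $R$ is a complete intersection if $\dim_kE^n$ is bounded by a polynomial in $n$. For $n\gg0$, we have
\begin{align}\label{E:Bound}
\dim_kE^n\leq\length_Z\hE^n\leq\length_{A_\fp}\hE^n=\length_{A_\fp}\Ext^n_X(\ck,\ck).
\end{align}
We bound the right hand side in two steps.

\emph{Step 1: $W$ is projective over $\kappa$.} We know that $R$ is Gorenstein. So by Corollary \ref{C:Colim} (a) and (c), $\Hom_{sg}(k,N)$ is finite dimensional over $k$ for every $N\in D_{sg}(Y)$. By \eqref{E:Finite}, it follows that $\Hom_{sg}(\ck,M)$ has finite length over $A_\fp$ for every $M\in D_{sg}(X)$.

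Suppose that $W$ is not projective. Then it contains a closed affine integral curve $C$: in a projective closure, take an integral curve that meets both $W$ and the boundary. For every $n\geq0$, the coherent $\co_C$-module $\cExt^n_X(\ck,\co_C)$ is non-zero at the generic point of $C$, since this point lies in $W$. Therefore
\begin{align*}
\Ext^n_X(\ck,\co_C)\cong\Gamma(C,\cExt^n_X(\ck,\co_C))
\end{align*}
has infinite dimension over $\kappa$. For $n\gg0$ this space is $\Hom_{sg}(\ck,\co_C[n])$, a contradiction.

\emph{Step 2: polynomial growth.} Write $\mathcal E^q=\cExt^q_X(\ck,\ck)$, and let $\mathcal J$ be the ideal sheaf of $W$. Let $U$ belong to a finite affine open cover of $X$. By Corollary \ref{C:Colim} (c), the endomorphism ring of $\ck|_U$ in $D_{sg}(U)$ is annihilated by a power of $\mathcal J(U)$. By Corollary \ref{C:Colim} (b), a fixed power of $\mathcal J$ therefore annihilates $\mathcal E^q$ for all $q\gg0$. In view of the local-to-global spectral sequence and the finite cohomological dimension of $X$, it suffices to bound
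\begin{align}\label{E:Sum}
\sum_p\length_{A_\fp}H^p(X,\mathcal E^q)
\end{align}
by a polynomial in $q$, for $q\gg0$.

Flat base change to the completion of $A_\fp$ does not alter the infinitesimal neighbourhoods of $W$, nor the sheaves $\mathcal E^q$ for $q\gg0$. So we may assume that $A$ is a quotient of a regular local ring $Q$ with residue field $\kappa$, and that $X$ is locally closed in some $\PP^N_Q$. The local rings of $X$ at points of $W$ are still complete intersections, because their completions have not changed. After replacing $X$ by a neighbourhood of $W$, the embedding is therefore regular. Let $\cn$ be its normal bundle. By Step 1, $W$ is closed in $\PP^N_\kappa$.

The Eisenbud operators \cite{Eis80} are canonical and hence glue to maps $\cn\otimes\mathcal E^q\to\mathcal E^{q+2}$. By Gulliksen's finiteness theorem \cite{Gul74}, \cite[Section 9.1]{Avramov}, they make $\bigoplus_q\mathcal E^q$ a finitely generated graded $\Sym\cn$-module. We discard the terms of small degree, separate even and odd $q$, and pass to the finitely many layers of the $\mathcal J$-adic filtration. It remains to show the following: if $\bigoplus_i\cm_i$ is a finitely generated graded $\Sym(\cn|_W)$-module on $W$, then $\sum_p\dim_\kappa H^p(W,\cm_i)$ is bounded by a polynomial in $i$.

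Choose a surjection $\co_W(-m)^{\oplus r}\to\cn|_W$. Then $\bigoplus_i\cm_i(mi)$ is a finitely generated graded module over $\co_{\PP^N_\kappa}[t_1,\ldots,t_r]$. So it is the sheafification of a finitely generated bigraded module over $\kappa[x_0,\ldots,x_N,t_1,\ldots,t_r]$. Take a finite free resolution of this module. It bounds the total cohomology of $\cm_i$ by a sum of terms
\begin{align}
\dim_\kappa\kappa[t_1,\ldots,t_r]_{i-b}\cdot\sum_p\dim_\kappa H^p\big(\PP^N_\kappa,\co(a-mi)\big),
\end{align}
where $(a,b)$ runs through a finite list that does not depend on $i$. Each term is bounded by a polynomial in $i$. This bounds \eqref{E:Sum} and hence \eqref{E:Bound}.\qed

\subsection{Proof of Theorem \ref{T:Local}}
Let $\Phi\colon D_{sg}(R)\to D_{sg}(S)$ be the equivalence, and let $k$ and $l$ be the residue fields of $R$ and $S$.

The hypothesis is symmetric in $R$ and $S$. Indeed, if $S$ is a hypersurface, then every object of $D_{sg}(S)$ is isomorphic to its second shift \cite{Eis80}, so $R$ is a hypersurface by \eqref{E:Periodic}. If $\opname{char}l=2$, then $2$ annihilates the non-zero object $\Phi^{-1}(l)$, so $\opname{char}k=2$. Thus the conclusion of Proposition \ref{P:Key} holds for both rings, using Proposition \ref{P:Clifford} (b) for hypersurfaces.

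(a) Let $\Gamma$ be the ring of natural endomorphisms of the identity functor of $D_{sg}(R)$ that commute with the shift. Both $R$ and, via $\Phi$, also $S$ map to $\Gamma$. Evaluation at the object $k$, followed by reduction modulo nilpotents, is a surjective ring homomorphism $\Gamma\to Z\to k$. Elements of its kernel act nilpotently on the object $k$, and all other elements act invertibly. In the same way, the object $\Phi^{-1}(l)$ gives a surjection $\Gamma\to l$.

By Lemma \ref{L:AV} (b), there is a non-zero morphism $\Phi^{-1}(l)\to k[n]$ for some $n$. So no element of $\Gamma$ is nilpotent on one of these objects and invertible on the other. Hence the two surjections have the same kernel, and $k\cong l$.

(b) By Theorem \ref{T:Main}, $S$ is Gorenstein. As in \cite{Kalck,KalckMF,Put1}, we compare two Serre functors. We use Auslander's duality \cite{Aus78}, see also \cite{Buchweitz}: if $T$ is a Gorenstein local ring and $M,N\in D_{sg}(T)$ vanish on the punctured spectrum, then there is an isomorphism
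\begin{align}\label{E:Auslander}
D_T\Hom_{sg}(M,N)\cong\Hom_{sg}(N,M[\dim T-1]),
\end{align}
natural in $M$ and $N$, where $D_T$ is Matlis duality.

By Corollary \ref{C:Colim} (c), $Z$ is an Artinian local ring that is finite over both $R$ and $S$. In particular, a power of the maximal ideal of $S$ annihilates $\Phi(k)$, so $\Phi(k)$ vanishes on the punctured spectrum. On $Z$-modules, both $D_R$ and $D_S$ are isomorphic to $D_Z$. The full subcategory of $D_{sg}(R)$ with objects $k[i]$, $i\in\Z$, is $Z$-linear. Applying \eqref{E:Auslander} for $R$ and for $S$, and then Yoneda's lemma, we obtain isomorphisms
\begin{align}
\theta_{k[i]}\colon k[i]\to k[i+r],\qquad r=\dim S-\dim R,
\end{align}
which are natural on this subcategory. For the units $\theta_i=\theta_{k[i]}[-i]\in\hE^r$, naturality reads
\begin{align}\label{E:Natural}
\theta_{i+n}u=u\theta_i\qquad\text{for all }u\in\hE^n\text{ and }i,n\in\Z.
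\end{align}
If $r\neq0$, then $R$ is a hypersurface by \eqref{E:Periodic}, and so $\opname{char}k\neq2$.

Suppose that $r$ is odd. Taking $u=\theta_i$ in \eqref{E:Natural} gives $\theta_{i+r}=\theta_i$. Taking for $u$ the central unit $t$ of Proposition \ref{P:Clifford} (a) gives $\theta_{i+2}=\theta_i$. So all $\theta_i$ are equal, and by \eqref{E:Natural} they are central. By Proposition \ref{P:Clifford} (c), $\dim R$ is even. By symmetry $\dim S$ is even as well, which contradicts the assumption on $r$.\qed

\section{Appendix: Kn\"orrer periodicity in characteristic two}
\noindent
For isolated complex hypersurface singularities, adding a single square to the equation always changes the singularity category \cite[Section 4]{Kalck}. We show that characteristic two behaves differently.

Let $(Q,\fm,k)$ be a complete regular local ring with $2=0$ in $Q$. Let $a\in Q$ be an element such that
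\begin{itemize}
\item[(i)] $a\in\fm\setminus\fm^2$, \quad or
\item[(ii)] the residue class $\bar a\in k$ is not a square.
\end{itemize}
In both cases, $Q'=Q[s]/(s^2+a)$ is a complete regular local ring.

\begin{thm}\label{T:Two}
For every $g\in\fm^2$, there is a triangle equivalence
\begin{align}
D_{sg}\big(Q'\llbracket u\rrbracket/(u^2+g)\big)\cong D_{sg}\big(Q\llbracket x,z\rrbracket/(x^2+g+az^2)\big).
\end{align}
The two rings are singular hypersurfaces of Krull dimensions $\dim Q$ and $\dim Q+1$.
\end{thm}

Taking $g=0$ gives \eqref{E:Whitney} for $Q=k\llbracket t\rrbracket$ and $a=t$, and it gives \eqref{E:Imperfect} for $Q=k$.

The proof describes maximal Cohen--Macaulay modules as ungraded matrix factorizations, cf.~\cite{AC}.

\begin{lem}\label{L:Ungraded}
Let $P$ be a ring with $2=0$, let $h\in P$ and let $T=P[x]/(x^2+h)$. Let $V$ and $V'$ be $T$-modules that are finite free over $P$. Then $\sHom_T(V,V')$ is the homology of $\Hom_P(V,V')$ with respect to the square-zero operator $f\mapsto xf+fx$.
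\end{lem}
\begin{proof}
The kernel of the operator is $\Hom_T(V,V')$. A $T$-linear map factors through a projective module if and only if it factors through $T\otimes_PV'\to V'$. The $T$-linear maps $V\to T\otimes_PV'$ are exactly the maps $v\mapsto x\otimes f(v)+1\otimes f(xv)$ with $f\in\Hom_P(V,V')$. The composite to $V'$ is $xf+fx$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Two}]
The two rings are
\begin{align*}
S=Q'[u]/(u^2+g)\qquad\text{and}\qquad R=Q\llbracket z\rrbracket[x]/(x^2+g+az^2).
\end{align*}
Since $(x+sz)^2=x^2+az^2$, the substitution $u=x+sz$ identifies $R\otimes_QQ'$ with $S\llbracket z\rrbracket$. So $S\llbracket z\rrbracket$ is flat over $S$ and free of rank two over $R$. The functor $V\mapsto V\llbracket z\rrbracket$ from finitely generated $S$-modules to $R$-modules is thus exact and preserves projectives. It induces a triangle functor
\begin{align}
F\colon D_{sg}(S)\to D_{sg}(R).
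\end{align}

\emph{$F$ is fully faithful.} By \cite{Buchweitz}, we may work with stable categories of maximal Cohen--Macaulay modules. Let $V$ and $V'$ be maximal Cohen--Macaulay $S$-modules. They are free over $Q'$. On $H=\Hom_Q(V,V')$, we have the commuting square-zero operators
\begin{align}
d(f)=uf+fu\qquad\text{and}\qquad\delta(f)=sf+fs.
\end{align}
Lemma \ref{L:Ungraded} for $T=Q'$ shows that $H_0:=\Hom_{Q'}(V,V')$ is both the kernel and the image of $\delta$. By the same lemma for $T=S$ and $T=R$, we have to show that the inclusion
\begin{align}
(H_0,d)\subseteq(H\llbracket z\rrbracket,\partial),\qquad\partial=d+z\delta,
\end{align}
induces an isomorphism on homology.

We first prove this with $H[z]$ in place of $H\llbracket z\rrbracket$. Let $f=\sum_{i=0}^nf_iz^i$ satisfy $\partial f\in H_0$. Then $\delta f_n=0$. If $n>0$, we write $f_n=\delta e$ and subtract $\partial(ez^{n-1})$, which lowers the degree of $f$. So $f$ is congruent to an element of $H_0$ modulo boundaries. This gives both surjectivity and injectivity on homology.

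In particular, the homology $L$ of $(H[z],\partial)$ is finitely generated over $Q$. By flatness, the homology of $H\llbracket z\rrbracket$ is $L\otimes_{Q[z]}Q\llbracket z\rrbracket$. This equals $L$ if $z$ acts nilpotently on $L/\fm L$, since $L$ is then $z$-adically complete.

By Lemma \ref{L:Ungraded}, $L$ is the module of stable homomorphisms $V[z]\to V'[z]$ over $R_0=Q[x,z]/(x^2+g+az^2)$. So it is supported on the singular locus of $R_0$. Hence it suffices to check that $R_0$ is regular at each of its points $\fn\subset Q[x,z]$ with $\fm\subseteq\fn$ and $z\notin\fn$. In case (i), we have $x\in\fn$, and the equation is congruent to $az^2$ modulo $\fn^2$. This is a regular parameter of $Q[x,z]_\fn$, because $(Q/(a))[x,z]$ is regular. In case (ii), the equation is a regular parameter even modulo $\fm$, because $k[x,z^{\pm1}]/(x^2+\bar az^2)\cong k(\sqrt{\bar a})[z^{\pm1}]$ is regular.

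\emph{$F$ is essentially surjective.} Since $S$ is complete, $D_{sg}(S)$ is idempotent complete. So the essential image of $F$ is a thick subcategory. By Takahashi \cite{Takahashi}, thick subcategories of the singularity category of a local hypersurface are determined by their supports. It is therefore enough to find, for each singular prime $\fp$ of $R$, an $S$-module $D$ such that $F(D)_\fp$ is not perfect over $R_\fp$.

All squares in $S\llbracket z\rrbracket$ lie in $R$, so there is a unique prime $\mathfrak P$ of $S\llbracket z\rrbracket$ over $\fp$. Put $D=S/(\mathfrak P\cap S)$. Then $F(D)_\fp=D\llbracket z\rrbracket_{\mathfrak P}$ is a local ring of the generic fibre of $D\to D\llbracket z\rrbracket$. This map has regular fibres, because $D[z]$ is excellent. So the residue field of $\mathfrak P$ has a finite free resolution over $D\llbracket z\rrbracket_{\mathfrak P}$. If $F(D)_\fp$ were perfect over $R_\fp$, then this residue field would be perfect over $R_\fp$ too. It is a non-zero vector space over the residue field of $R_\fp$, so $R_\fp$ would be regular. This contradicts the choice of $\fp$.
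\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} L.~Amorim, C.-H.~Cho, \emph{Ungraded matrix factorizations as mirrors of non-orientable Lagrangians}, preprint, 2022.
\bibitem{Aus78} M.~Auslander, \emph{Functors and morphisms determined by objects}, in: Representation theory of algebras (Philadelphia, 1976), Lecture Notes in Pure Appl. Math. \textbf{37}, Dekker, 1978, 1--244.
\bibitem{Avramov} L.~Avramov, \emph{Infinite free resolutions}, in: Six lectures on commutative algebra, Progr. Math. \textbf{166}, Birkh\"auser, 1998, 1--118.
\bibitem{AV} L.~Avramov, O.~Veliche, \emph{Stable cohomology over local rings}, Adv. Math. \textbf{213} (2007), 93--139.
\bibitem{Bel} A.~Beligiannis, \emph{The homological theory of contravariantly finite subcategories: Auslander--Buchweitz contexts, Gorenstein categories and (co-)stabilization}, Comm. Algebra \textbf{28} (2000), 4547--4596.
\bibitem{Buchweitz} R.-O.~Buchweitz, \emph{Maximal Cohen--Macaulay modules and Tate cohomology}, Math. Surveys Monogr. \textbf{262}, Amer. Math. Soc., 2021.
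\bibitem{BEH} R.-O.~Buchweitz, D.~Eisenbud, J.~Herzog, \emph{Cohen--Macaulay modules on quadrics}, in: Lecture Notes in Math. \textbf{1273}, Springer, 1987, 58--116.
\bibitem{Chen} X.-W.~Chen, \emph{The singularity category of an algebra with radical square zero}, Doc. Math. \textbf{16} (2011), 921--936.
\bibitem{Eis80} D.~Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. \textbf{260} (1980), 35--64.
\bibitem{Goto} S.~Goto, \emph{Vanishing of $\mathrm{Ext}^i_A(M,A)$}, J. Math. Kyoto Univ. \textbf{22} (1982), 481--484.
\bibitem{Gul74} T.~Gulliksen, \emph{A change of ring theorem with applications to Poincar\'e series and intersection multiplicity}, Math. Scand. \textbf{34} (1974), 167--183.
\bibitem{Gul80} \bysame, \emph{On the deviations of a local ring}, Math. Scand. \textbf{47} (1980), 5--20.
\bibitem{HQW} Y.~Han, Y.~Qin, X.~Wang, \emph{Singular equivalences of $n$-adjoint type and standard eventually homological isomorphisms}, arXiv:2609.03365.
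\bibitem{HLS} D.~Hern\'andez Ruip\'erez, A.~C.~L\'opez Mart\'in, F.~Sancho de Salas, \emph{Relative integral functors for singular fibrations and singular partners}, J. Eur. Math. Soc. \textbf{11} (2009), 597--625.
\bibitem{Kalck} M.~Kalck, \emph{A new equivalence between singularity categories of commutative algebras}, arXiv:2103.06584.
\bibitem{KalckMF} \bysame, \emph{Classifying dg-categories of matrix factorizations}, arXiv:2108.03292.
\bibitem{KV} B.~Keller, D.~Vossieck, \emph{Sous les cat\'egories d\'eriv\'ees}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{305} (1987), 225--228.
\bibitem{Knoerrer} H.~Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface singularities I}, Invent. Math. \textbf{88} (1987), 153--164.
\bibitem{Mart} A.~Martsinkovsky, \emph{A remarkable property of the (co)syzygy modules of the residue field of a nonregular local ring}, J. Pure Appl. Algebra \textbf{110} (1996), 9--13.
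\bibitem{Matsui} H.~Matsui, \emph{Singular equivalences of commutative noetherian rings and reconstruction of singular loci}, J. Algebra \textbf{522} (2019), 170--194.
\bibitem{Orlov04} D.~Orlov, \emph{Triangulated categories of singularities and D-branes in Landau--Ginzburg models}, Tr. Mat. Inst. Steklova \textbf{246} (2004), 240--262.
\bibitem{Orlov06} \bysame, \emph{Triangulated categories of singularities and equivalences between Landau--Ginzburg models}, Sb. Math. \textbf{197} (2006), 1827--1840.
\bibitem{Put1} T.~J.~Puthenpurakal, \emph{On the stable category of maximal Cohen--Macaulay modules over Gorenstein rings}, arXiv:2107.05237.
\bibitem{Put2} \bysame, \emph{On the stable category of maximal Cohen--Macaulay modules over Gorenstein rings-II}, arXiv:2609.18626.
\bibitem{Takahashi} R.~Takahashi, \emph{Classifying thick subcategories of the stable category of Cohen--Macaulay modules}, Adv. Math. \textbf{225} (2010), 2076--2116.
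\end{thebibliography}
\end{document}
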